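\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The Paulsen Problem, Stretching, and Brouwer's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Paulsen problem asks how far $n$ vectors in $\R^d$ must be moved to become an equal norm Parseval frame, if they already satisfy both conditions up to a factor of $1\pm\eps$.
Kwok, Lau, Lee and Ramachandran proved that squared distance $O(d^{13/2}\eps)$ suffices for every $n$.
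Hamilton and Moitra derived the bound $O(d^2\eps)$ from Barthe's theorem on radial isotropic position.

We give a shorter proof that needs no scaling theorem.
Every vector is stretched slightly, by an explicit formula that depends on one symmetric matrix.
The norms are equal and the movement is small for all choices of this matrix, and Brouwer's fixed point theorem provides a choice for which the frame is tight.
The resulting bound is $10d^2\eps$ in general and $10d\eps$ when $n\ge 2d$.
A standard complementation step then gives the optimal bound $O(d\eps)$ for real frames, for all $n$ and $d$.
\end{abstract}

\section{Introduction}

Let $n\ge d\ge1$ and $\eps>0$.
We identify vectors $u_1,\ldots,u_n\in\R^d$ with the $d\times n$ matrix $U$ that has them as columns.
We call $U$ an \emph{$\eps$-nearly equal norm Parseval frame} if
\begin{equation}\label{e:nearly}
(1-\eps)I\preceq\sum_{j=1}^n u_ju_j^T\preceq(1+\eps)I
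\quad\text{and}\quad
(1-\eps)\frac dn\le\norm{u_j}^2\le(1+\eps)\frac dn\quad\text{for all }j.
\end{equation}
The \emph{equal norm Parseval frames} are the solutions of \eqref{e:nearly} with $\eps=0$.
They form a compact set $\F$.
We write $\dist^2(U,V)=\norm{U-V}_F^2=\sum_j\norm{u_j-v_j}^2$ and $\dist^2(U,\F)=\inf_{V\in\F}\dist^2(U,V)$.

\begin{definition}[the Paulsen problem]
Determine how large $\dist^2(U,\F)$ can be when $U$ satisfies \eqref{e:nearly}.
In particular, decide whether it is bounded by a polynomial in $d$ and $\eps$ alone.
\end{definition}

\subsection{History and Motivations}

Numerical methods for frame design, such as those of Holmes and Paulsen~\cite{HP}, produce frames that meet the two conditions only approximately.
Paulsen asked whether an exact frame must lie nearby, so that conclusions drawn from the approximate one can be trusted.
Each condition is easy to restore by itself, and the difficulty is that restoring one disturbs the other.

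\subsection{Previous Work on the Paulsen Problem}

The first estimates, by Bodmann and Casazza~\cite{BC} and by Casazza, Fickus and Mixon~\cite{CFM}, depend on $n$.
Kwok, Lau, Lee and Ramachandran~\cite{KLLR} removed this dependence and obtained $O(d^{13/2}\eps)$, through a smoothed analysis of continuous operator scaling.
No general bound can be better than $O(d\eps)$; see~\cite{CC,BKN}.

The simplest earlier proof that we know for real frames is due to Hamilton and Moitra~\cite{HM}, and it gives $20d^2\eps$.
They move the vectors into general position and apply the theorem of Barthe~\cite{Barthe} and Forster~\cite{Forster} to put them in radial isotropic position.
They then bound the movement by a majorization and transport argument.

Ramachandran~\cite{Ram} proved the bound $O(d\eps)$ in a restricted range of parameters.
Ramachandran and Lau~\cite[Section~7]{RL} have announced it for all real frames, with the proof to appear.
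Mixon, Needham and Shonkwiler~\cite{MNS} recently gave a short proof of the bound $3d\eps$ for complex frames.
Their construction multiplies by $i$, and they point out that it does not apply over $\R$.

\subsection{Results and Techniques}

Our goal is a simple proof of the following theorem, which contains the main theorem of~\cite{KLLR}.

\begin{theorem}\label{t:main}
If $U$ is an $\eps$-nearly equal norm Parseval frame in $\R^d$, then $\dist^2(U,\F)\le 10d^2\eps$.
\end{theorem}

The proof controls each vector separately.

\begin{theorem}\label{t:each}
If $U$ is an $\eps$-nearly equal norm Parseval frame and $n>d$, then there is $V\in\F$ with
\[
\norm{u_j-v_j}^2\le\frac{5d\eps}{n-d}\quad\text{for every }j.
\]
\end{theorem}

The earlier proofs for real frames first reach an exact frame and then have to estimate how far they have moved.
We reverse the order.
We write down a family of equal norm frames, indexed by the symmetric matrices of trace zero, all of which are visibly close to $U$.
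The failure of the Parseval condition is again a symmetric matrix of trace zero, so it is a vector field on the parameter space.
One inequality shows that this field points inward on a large sphere, and hence it has a zero.

Apart from linear algebra, the proof uses only Jensen's inequality, Hadamard's inequality and Brouwer's theorem.
It does not even assume that $\F$ is nonempty.
When $n\ge2d$, Theorem~\ref{t:each} already gives the optimal order, and the remaining cases reduce to this one.

\begin{theorem}\label{t:optimal}
If $U$ is an $\eps$-nearly equal norm Parseval frame in $\R^d$, then $\dist^2(U,\F)\le 100d\eps$.
\end{theorem}

\subsection{Related Work on Frame Scaling}

Our stretch is a damped form of the map $u\mapsto e^{-A/2}u/\norm{e^{-A/2}u}$ that defines radial isotropic position.
The determinant estimate in Lemma~\ref{l:energy} is a form of the coercivity bound familiar from that theory~\cite{Barthe,Forster}.
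From Hamilton and Moitra~\cite{HM} we take the passage to general position and the idea of following squared coordinates in an eigenbasis.

Mixing a little of a strongly compensating frame into the input, in such a way that squared quantities average, is also the principle of the complex construction in~\cite{MNS}.
Balancing a configuration by a topological argument is an old device, used by Hersch~\cite{Hersch} and by Bourguignon, Li and Yau~\cite{BLY}.
The complementation step is due to Cahill and Casazza~\cite{CC}, and it is used in the same way in~\cite{MNS}.
Our contribution is the stretch in Definition~\ref{d:stretch}, together with the observation that a slight stretch is enough for the topological argument.

\subsection{Organization and Overview}

Section~\ref{s:stretch} contains the entire proof of Theorems~\ref{t:main} and~\ref{t:each}.
Section~\ref{s:naimark} is needed only for the improvement in Theorem~\ref{t:optimal}.

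\section{The Paulsen Problem and Stretching}\label{s:stretch}

We define the stretch in Subsection~\ref{ss:def}.
In Subsection~\ref{ss:proof} we prove the theorems assuming one inequality, which is established in Subsection~\ref{ss:energy}.

\subsection{Formulas for the Stretch}\label{ss:def}

\begin{definition}[stretch and energy]\label{d:stretch}
Let $u\in\R^d$ be nonzero, let $s\ge0$, and let $A$ be a symmetric $d\times d$ matrix.
The \emph{stretch} of $u$ by $s$ with respect to $A$, and the \emph{energy} of $u$, are
\[
w:=\Big(I+s\,\frac{e^{-A}}{u^Te^{-A}u}\Big)^{1/2}u
\qquad\text{and}\qquad
E(u,A):=\frac{u^TAe^{-A}u}{u^Te^{-A}u}.
\]
\end{definition}

In an eigenbasis of $A$, the stretch adds a total of $s$ to the squared coordinates of $u$, favoring those with small eigenvalues.
The vector $w$ is continuous in $A$, and it does not change when a multiple of $I$ is added to $A$.

\begin{lemma}\label{l:formulas}
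The stretch satisfies
\[
\norm{w}^2=\norm{u}^2+s,\qquad
w^TAw=u^TAu+s\,E(u,A),\qquad
\inner{u}{w}\ge\norm{u}^2.
\]
\end{lemma}

\begin{proof}
Let $M$ be the matrix in parentheses.
It commutes with $A$, so $\norm{w}^2=u^TMu$ and $w^TAw=u^TAMu$.
Since $M\succeq I$, we also have $\inner{u}{w}=u^TM^{1/2}u\ge\norm{u}^2$.
\end{proof}

\subsection{A Bound on the Paulsen Problem}\label{ss:proof}

We say that $U$ is in \emph{general position} if every $d$ of its vectors are linearly independent.
The next lemma says that in this case the $n$ vectors together have little more energy than the $d$ eigenvectors of the matrix.

\begin{lemma}\label{l:energy}
If $U$ is in general position, then there is a constant $C=C(U)$ such that
\[
\sum_{j=1}^nE(u_j,B)\le\tr B+C
\]
for every symmetric matrix $B$ whose smallest eigenvalue is $0$.
\end{lemma}

The size of $C$ will play no role.

\begin{proof}[Proof of Theorem~\ref{t:each}]
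We may assume that $U$ is in general position.
Indeed, any $U$ is a limit of frames in general position that satisfy \eqref{e:nearly} with errors tending to $\eps$, and the conclusion passes to the limit because $\F$ is compact.

\medskip\noindent{\bf The family.}
Set
\[
t:=\frac{2\eps n}{n-d}\ge2\eps
\qquad\text{and}\qquad
s_j:=(1+t)\frac dn-\norm{u_j}^2,
\qquad\text{so that}\qquad
0\le s_j\le(t+\eps)\frac dn.
\]
For a symmetric matrix $A$, let $w_j(A)$ be the stretch of $u_j$ by $s_j$ with respect to $A$, and let
\[
\Phi(A):=\sum_{j=1}^nw_j(A)w_j(A)^T-(1+t)I.
\]
By Lemma~\ref{l:formulas}, $\norm{w_j(A)}^2=(1+t)d/n$ for every $j$, and so $\tr\Phi(A)=0$.
Thus $\Phi$ maps the space $\mathcal S$ of symmetric matrices of trace zero continuously into itself.
We give $\mathcal S$ the inner product $\inner{X}{Y}=\tr(XY)$.

\medskip\noindent{\bf Finding a zero.}
Let $A\in\mathcal S$ and $B:=A-\lambda_{\min}(A)I\succeq0$.
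Then $\Phi(B)=\Phi(A)$, and each $E(u_j,B)$ is nonnegative.
By Lemma~\ref{l:formulas}, then \eqref{e:nearly} and Lemma~\ref{l:energy}, and then the choice of $t$,
\begin{align*}
\inner{\Phi(A)}{A}=\inner{\Phi(B)}{B}
&=\sum_{j=1}^nu_j^TBu_j+\sum_{j=1}^ns_jE(u_j,B)-(1+t)\tr B\\
&\le(1+\eps)\tr B+(t+\eps)\frac dn\,(\tr B+C)-(1+t)\tr B\\
&=-\eps\Big(1-\frac dn\Big)\tr B+(t+\eps)\frac dn\,C.
\end{align*}
As $\tr B\ge\norm{B}_F\ge\norm{A}_F$, there is a radius $R>0$ such that $\inner{\Phi(A)}{A}<0$ whenever $\norm{A}_F=R$.

If $\Phi$ had no zero, then $A\mapsto R\,\Phi(A)/\norm{\Phi(A)}_F$ would map the closed ball of radius $R$ in $\mathcal S$ continuously into itself.
Brouwer's theorem would give a fixed point $A$, which would satisfy $\norm{A}_F=R$ and $\inner{\Phi(A)}{A}>0$.
This is impossible, so $\Phi(A)=0$ for some $A$.
For this $A$, the vectors $v_j:=w_j(A)/\sqrt{1+t}$ form an equal norm Parseval frame.

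\medskip\noindent{\bf The movement.}
By Lemma~\ref{l:formulas},
\[
\inner{u_j}{v_j}\ge\frac{\norm{u_j}^2}{\sqrt{1+t}}\ge\frac{1-\eps}{\sqrt{1+t}}\cdot\frac dn\ge\Big(1-\frac t2-\eps\Big)\frac dn.
\]
Since $\norm{u_j}^2+\norm{v_j}^2\le(2+\eps)d/n$, we conclude that
\[
\norm{u_j-v_j}^2\le(t+3\eps)\frac dn\le\frac{5t}{2}\cdot\frac dn=\frac{5d\eps}{n-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $n>d$, sum the bound of Theorem~\ref{t:each} over $j$ and use $n/(n-d)\le d+1\le2d$.
For $n=d$, take the polar decomposition $U=(UU^T)^{1/2}X$ with $XX^T=I$.
In terms of the eigenvalues $\lambda_i$ of $UU^T$,
\begin{equation}\label{e:polar}
\dist^2(U,X)=\sum_{i=1}^d(\sqrt{\lambda_i}-1)^2\le\sum_{i=1}^d|\lambda_i-1|\le d\eps.
\end{equation}
The matrix $X$ is orthogonal, so it lies in $\F$.
\end{proof}

\subsection{Upper Bound on the Energy}\label{ss:energy}

\begin{proof}[Proof of Lemma~\ref{l:energy}]
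Let $z_j:=u_j^Te^{-B}u_j$, and let $x_1,\ldots,x_d$ be an orthonormal eigenbasis of $B$ with eigenvalues $b_1,\ldots,b_d$.
For fixed $j$, the weights $p_i:=e^{-b_i}\inner{x_i}{u_j}^2/z_j$ sum to one.
Jensen's inequality gives
\begin{equation}\label{e:jensen}
E(u_j,B)=\sum_{i=1}^dp_ib_i\le\log\sum_{i=1}^dp_ie^{b_i}=\log\frac{\norm{u_j}^2}{z_j}.
\end{equation}
It remains to bound $\prod_jz_j$ from below.
By general position, there is $\gamma=\gamma(U)>0$ such that $GG^T\succeq\gamma I$ for every matrix $G$ formed by $d$ of the vectors.
Relabel the vectors so that $z_1\le\cdots\le z_n$, and let $G$ be formed by the first $d$.
The positive definite matrix $G^Te^{-B}G$ has diagonal entries $z_1,\ldots,z_d$.
By Hadamard's inequality, and because $e^{-B}$ has the eigenvalue $1$,
\[
z_1\cdots z_d\ge\det(G^Te^{-B}G)\ge\gamma^de^{-\tr B}
\qquad\text{and}\qquad
d\,z_d\ge\tr(e^{-B}GG^T)\ge\gamma.
\]
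Hence $z_j\ge\gamma/d$ for all $j>d$, and $\prod_jz_j\ge(\gamma/d)^ne^{-\tr B}$.
Summing \eqref{e:jensen} over $j$ proves the lemma with $C=\sum_j\log(d\norm{u_j}^2/\gamma)$.
\end{proof}

\section{Improved Bound through Naimark Complements}\label{s:naimark}

Theorem~\ref{t:each} loses more than a constant factor only when $n$ is close to $d$.
In that case we follow~\cite{CC} and apply it in dimension $n-d$ instead.
Note that its proof allows any $\eps>0$, including $\eps\ge1$.

\begin{proof}[Proof of Theorem~\ref{t:optimal}]
For $n=d$ the bound is \eqref{e:polar}, and for $n\ge2d$ Theorem~\ref{t:each} gives $10d\eps$.
So let $d<n<2d$.
By Theorem~\ref{t:each}, $\F$ is nonempty.
If $\eps>1/2$, then every $V\in\F$ has $\dist^2(U,V)\le2(2+\eps)d\le10d\eps$.
We therefore assume $\eps\le1/2$.

\medskip\noindent{\bf Passing to the complement.}
Let $X:=(UU^T)^{-1/2}U$.
As in \eqref{e:polar}, $\dist^2(U,X)\le d\eps$.
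The squared column norms of $X$ lie between $\frac{1-\eps}{1+\eps}\cdot\frac dn$ and $\frac{1+\eps}{1-\eps}\cdot\frac dn$, so they are within $4\eps d/n$ of $d/n$.

Complete the rows of $X$ to an orthonormal basis of $\R^n$, and let $X'$ be the $(n-d)\times n$ matrix of the new rows.
Its columns satisfy $\norm{x_j'}^2=1-\norm{x_j}^2$.
Thus $X'$ is an $\eps'$-nearly equal norm Parseval frame in $\R^{n-d}$ with $\eps'=4\eps d/(n-d)$.
Theorem~\ref{t:each} gives an equal norm Parseval frame $V'$ in $\R^{n-d}$ with
\[
\dist^2(X',V')\le n\cdot\frac{5(n-d)\eps'}{d}=20n\eps\le40d\eps.
\]

\medskip\noindent{\bf Passing back.}
Complete the rows of $V'$ to an orthonormal basis, and let $V$ be the $d\times n$ matrix of the new rows.
Then $V\in\F$ and $V^TV=I-V'^TV'$.
After multiplying $V$ on the left by an orthogonal matrix, we may assume that $P:=XV^T$ is symmetric positive semidefinite.
Since $X$ and $V$ have orthonormal rows, $P^2\preceq P\preceq I$.
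Using $P^2=XV^TVX^T$ and $XX'^T=0$, we get
\begin{align*}
\dist^2(X,V)=2\tr(I-P)\le2\tr(I-P^2)
&=2\norm{XV'^T}_F^2\\
&=2\norm{X(V'-X')^T}_F^2\le2\dist^2(X',V')\le80d\eps.
\end{align*}
By the triangle inequality, $\dist^2(U,V)\le(1+\sqrt{80})^2d\eps\le100d\eps$.
\end{proof}

\section{Conclusions and Discussions}

A small stretch of each vector is enough to turn a nearly equal norm Parseval frame into an exact one, up to a common rescaling.
We close with three remarks.

\begin{enumerate}
\item When $n\ge2d$, Theorem~\ref{t:each} moves every vector by at most $\sqrt{10\eps}$ times the target length $\sqrt{d/n}$.
This is stronger than a bound on the total squared distance.

\item By the equivalence in~\cite{CC}, Theorem~\ref{t:optimal} also gives the bound $O(d\eps)$ for the projection problem.

\item Brouwer's theorem does not give an efficient algorithm, whereas Hamilton and Moitra~\cite{HM} can compute their frame to any precision.
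We leave open whether a zero of $\Phi$ can be approximated in polynomial time.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BKN}
S.~A. Ballas, F.~Karabatman and T.~Needham.
Geometric perspective on concentration phenomena in frame theory.
arXiv:2605.03867, 2026.

\bibitem{Barthe}
F.~Barthe.
On a reverse form of the Brascamp--Lieb inequality.
\emph{Invent. Math.} 134:335--361, 1998.

\bibitem{BC}
B.~G. Bodmann and P.~G. Casazza.
The road to equal-norm Parseval frames.
\emph{J. Funct. Anal.} 258:397--420, 2010.

\bibitem{BLY}
J.-P. Bourguignon, P.~Li and S.-T. Yau.
Upper bound for the first eigenvalue of algebraic submanifolds.
\emph{Comment. Math. Helv.} 69:199--207, 1994.

\bibitem{CC}
J.~Cahill and P.~G. Casazza.
The Paulsen problem in operator theory.
\emph{Oper. Matrices} 7:117--130, 2013.

\bibitem{CFM}
P.~G. Casazza, M.~Fickus and D.~G. Mixon.
Auto-tuning unit norm frames.
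\emph{Appl. Comput. Harmon. Anal.} 32:1--15, 2012.

\bibitem{Forster}
J.~Forster.
A linear lower bound on the unbounded error probabilistic communication complexity.
\emph{J. Comput. System Sci.} 65:612--625, 2002.

\bibitem{HM}
L.~Hamilton and A.~Moitra.
The Paulsen problem made simple.
\emph{Israel J. Math.} 246:299--313, 2021. arXiv:1809.04726.

\bibitem{Hersch}
J.~Hersch.
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
\emph{C. R. Acad. Sci. Paris S\'er. A} 270:1645--1648, 1970.

\bibitem{HP}
R.~B. Holmes and V.~I. Paulsen.
Optimal frames for erasures.
\emph{Linear Algebra Appl.} 377:31--51, 2004.

\bibitem{KLLR}
T.~C. Kwok, L.~C. Lau, Y.~T. Lee and A.~Ramachandran.
The Paulsen problem, continuous operator scaling, and smoothed analysis.
In \emph{Proc. 50th STOC}, 182--189, 2018. arXiv:1710.02587.

\bibitem{MNS}
D.~G. Mixon, T.~Needham and C.~Shonkwiler.
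Optimal bounds for the complex Paulsen problem.
arXiv:2612.11269, 2026.

\bibitem{Ram}
A.~Ramachandran.
\emph{Geodesic Convex Analysis of Group Scaling for the Paulsen Problem and the Tensor Normal Model}.
PhD thesis, University of Waterloo, 2021.

\bibitem{RL}
A.~Ramachandran and L.~C. Lau.
Optimal bounds for Tyler's M-estimator for elliptical distributions.
In \emph{Proc. 37th ALT}, PMLR 313, 2026.

\end{thebibliography}

\end{document}
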